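\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{etoolbox}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcounter{cl}
\AtBeginEnvironment{theorem}{\setcounter{cl}{0}}
\AtBeginEnvironment{lemma}{\setcounter{cl}{0}}
\AtBeginEnvironment{proposition}{\setcounter{cl}{0}}
\newtheorem{claim}[cl]{Claim}

\newcommand{\crit}{\operatorname{crit}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\st}{\mid}
\newcommand{\res}{\upharpoonright}
\newcommand{\bC}{\mathbb{C}}
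\newcommand{\bD}{\mathbb{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}

\title{Every singular cardinal can be J\'onsson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under GCH there are J\'onsson algebras on $\omega$ and on all successor cardinals. We study whether any other cardinal has to carry one. Starting from an extendible cardinal, we show that (i) it is consistent with GCH that no other cardinal does, so that all singular cardinals of all cofinalities are J\'onsson simultaneously, and (ii) it is consistent with Martin's Maximum that all singular cardinals are J\'onsson. In particular $\aleph_{\omega_1}$ can be J\'onsson, and even $\aleph_2$-Rowbottom.
\end{abstract}

\maketitle

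\section{Introduction}

An algebra is a set equipped with countably many finitary operations. By the L\"owenheim--Skolem theorem, an uncountable algebra has proper subalgebras of every smaller infinite size. J\'onsson's problem asks for which cardinals the same is true without lowering the size. It is usually studied in terms of colorings. For a function $F$ defined on $[\lambda]^{<\omega}$ and a set $B\subseteq\lambda$, we write
\[ F[B]=\{F(s)\st s\in[B]^{<\omega}\}. \]

\begin{definition}
A \emph{J\'onsson algebra} is an infinite algebra with no proper subalgebra of the same cardinality. An infinite cardinal $\lambda$ is \emph{J\'onsson} if there is no J\'onsson algebra of size $\lambda$. Equivalently, for every $F\colon[\lambda]^{<\omega}\to\lambda$ there is $H\in[\lambda]^\lambda$ with $F[H]\neq\lambda$.
\end{definition}

The equivalence, and the basic theory of these cardinals, can be found in \cite[Section 8]{Ka}. A stronger requirement is that only few colors remain.

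\begin{definition}
A cardinal $\lambda$ is \emph{$\nu$-Rowbottom} if for every $\gamma<\lambda$ and every $F\colon[\lambda]^{<\omega}\to\gamma$ there is $H\in[\lambda]^\lambda$ with $|F[H]|<\nu$. It is \emph{Rowbottom} if it is uncountable and $\aleph_1$-Rowbottom.
\end{definition}

None of the $\aleph_n$ is J\'onsson, and by a theorem of Erd\H{o}s, Hajnal and Rado, $\nu^+$ is not J\'onsson when $2^\nu=\nu^+$ (see \cite{EHR}, \cite{EH66}). Under GCH, J\'onsson's problem is therefore a problem about limit cardinals. Prikry \cite{Pr} proved that singular limits of measurable cardinals are J\'onsson, and that a measurable cardinal stays J\'onsson when it is singularized by his forcing. These examples are fixed points of the aleph function. This leaves two questions: (i) can an accessible singular cardinal, such as $\aleph_\omega$ or $\aleph_{\omega_1}$, be J\'onsson? and (ii) does ZFC, or ZFC + GCH, prove that \emph{some} singular cardinal carries a J\'onsson algebra?

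The work on (i) has produced lower bounds in consistency strength, for instance those of Donder and Koepke \cite{DK}. It has also produced sufficient conditions in the form of infinite Chang conjectures and generic rank-to-rank embeddings; see Eskew \cite{Es}, where the problem for $\aleph_\omega$ is recorded as open, and Dimonte \cite{Di}. In uncountable cofinality one cannot deal with a single cardinal at a time, because the least J\'onsson cardinal is regular or has cofinality $\omega$ (see \cite[Section 8]{Ka}).

We give a negative answer to (ii), and with it a positive answer to all instances of (i) in a single model. We prove two theorems, the second being a consequence of the first.

\begin{theorem}\label{thm:above}
Suppose that $\theta$ is extendible. Then there is a class generic extension satisfying ZFC in which
\begin{enumerate}
\item $\theta$ is supercompact and $2^\nu=\nu^+$ for all cardinals $\nu\geq\theta$,
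\item every singular cardinal $\lambda>\theta$ is $\nu$-Rowbottom for some $\nu<\lambda$, and
\item $\theta^{+\rho}$ is $\theta^{++}$-Rowbottom for every infinite regular $\rho<\theta$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:main}
If ZFC is consistent with an extendible cardinal, then it is consistent with each of the following.
\begin{enumerate}
\item GCH holds, and the cardinals which carry a J\'onsson algebra are exactly $\omega$ and the infinite successor cardinals. One can require in addition either that $\aleph_{\omega_1}$ is $\aleph_2$-Rowbottom, or that $\aleph_\omega$ is Rowbottom.
\item Martin's Maximum holds, and every singular cardinal is J\'onsson.
\end{enumerate}
\end{theorem}

Thus the theorem of Erd\H{o}s, Hajnal and Rado already accounts for all uncountable cardinals on which GCH guarantees a J\'onsson algebra.

The limit stages of the construction resemble those in the work of Ben-Neria and M\"uller \cite{BM} on rank-to-rank extenders. They pass a limit stage by concatenating pieces whose critical points increase to a singular cardinal $\lambda$, and they recover an object of size $\lambda$ from the tree of its bounded approximations. Our pieces, which we call Chang systems, are what remains of highly complete ultrafilters after a collapse. Since all cofinalities have to be treated, closure of these systems takes over the role that absoluteness of well-foundedness has in \cite{BM}.

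Several other ingredients are known. The way we combine the pieces extends Prikry's argument \cite{Pr} and Shelah's argument for free subsets of small cardinals \cite{Sh}. The instances of Chang's conjecture that we start from, and the idea of collapsing between their source and target, are due to Levinski, Magidor and Shelah \cite{LMS}, Hayut \cite{Ha}, and Eskew and Hayut \cite{EsHa}. These papers are the closest earlier work. What we add is, first, that such an instance can be measured by an ultrafilter, which allows infinitely many instances to be combined. Second, each new instance can be produced by an embedding which copies the entire previous construction. All singular cardinals that appear at a successor step lie in the copy, and they inherit their partition properties by elementarity.

\section{Basic definitions and observations}\label{sec:basic}

Stronger conditions are smaller. A poset is \emph{$\rho$-closed} if all descending sequences of length ${<}\rho$ have lower bounds, and \emph{$\rho$-directed closed} if all directed subsets of size ${<}\rho$ do. We use the standard facts on iterated forcing and on lifting embeddings as presented in \cite{Cu}. A cardinal $\theta$ is \emph{extendible} if for every $\eta>\theta$ there are $\eta'$ and an elementary $j\colon V_\eta\to V_{\eta'}$ with $\crit(j)=\theta$ and $j(\theta)>\eta$.

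Call a singular cardinal $\lambda$ \emph{good} if it is $\sigma^+$-Rowbottom for some infinite cardinal $\sigma<\lambda$.

\begin{lemma}\label{lem:good}
Let $\lambda$ be singular and $\sigma^+$-Rowbottom, where $\omega\leq\sigma<\lambda$.
\begin{enumerate}
\item $\lambda$ is J\'onsson.
\item $\lambda$ is $\sigma^+$-Rowbottom in every extension with no new subsets of $\lambda$.
\item If $\lambda$ is a strong limit and $|\bP|<\lambda$, then $\bP$ forces that $\lambda$ is $|\sigma|^+$-Rowbottom.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), given $F\colon[\lambda]^{<\omega}\to\lambda$, replace all values $\geq\sigma^+$ by $0$. As $\sigma^+<\lambda$, the new function takes at most $\sigma$ values on some $H\in[\lambda]^\lambda$. Then $\sigma^+\not\subseteq F[H]$. Part (2) is immediate.

For (3), let $\dot F$ name a function from $[\lambda]^{<\omega}$ to some $\gamma<\lambda$, and put
\[ F^*(s)=\{(p,\xi)\in\bP\times\gamma\st p\Vdash\dot F(s)=\xi\}. \]
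Since $\lambda$ is a strong limit, $F^*$ has fewer than $\lambda$ values. Take $H\in[\lambda]^\lambda$ with $|F^*[H]|\leq\sigma$. In the extension $\lambda$ is still a cardinal, and the value of $\dot F$ at $s$ depends only on $F^*(s)$. So $H$ is as required.
\end{proof}

The next definition describes the pieces from which we will assemble sets with few colors.

\begin{definition}\label{def:system}
Let $\sigma\leq\tau<\tau'$ be infinite cardinals. A \emph{$(\sigma,\tau,\tau')$-Chang system} is a nonempty $\tau^+$-closed poset $\bD$, together with sets $S_d$ for $d\in\bD$, such that
\begin{enumerate}[(a)]
\item $\emptyset\neq S_d\subseteq[\tau']^\tau$, and $S_e\subseteq S_d$ whenever $e\leq d$, and
\item for every $d\in\bD$ and every function $\Phi$ on $[\tau']^{<\omega}$ with at most $2^\tau$ values, there is $e\leq d$ such that $\bigcup_{B\in S_e}\Phi[B]$ has size at most $\sigma$.
\end{enumerate}
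\end{definition}

Such a system is also a $(\sigma',\tau,\tau')$-Chang system whenever $\sigma\leq\sigma'\leq\tau$.

\begin{lemma}\label{lem:preserve}
A $(\sigma,\tau,\tau')$-Chang system remains one in every extension which adds no $\tau'$-sequences of ground model sets.
\end{lemma}

\begin{proof}
Cardinals up to $\tau'$ are preserved, and descending sequences in $\bD$ of length ${<}\tau^+$ lie in the ground model. In (b) only the fibers of $\Phi$ matter. So we may assume that $\Phi$ maps into $\mathcal P(\tau)$, and then $\Phi$ lies in the ground model too.
\end{proof}

Our use of extendibility is confined to the following proposition. It is an instance of Laver's preparation \cite{La}, carried out with a Laver function for extendibility as in Corazza \cite{Co}. Statements of this kind are known as resurrection principles; see \cite{HJ} and especially Tsaprounis \cite{Ts}. We include a proof of the form we need.

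\begin{proposition}\label{prop:resurrection}
Let $\theta$ be extendible. There is a poset $\bL$ such that the following holds whenever $G\subseteq\bL$ is generic and $W$ is an extension of $V[G]$ by a $\theta$-directed closed set forcing.

For every sufficiently large regular $\chi$ there is a $\chi^+$-directed closed poset $\bR\in W$ such that in every $\bR$-extension $W'$ of $W$ there are a regular $\chi'$ and an elementary embedding
\[ j\colon H(\chi)^W\to H(\chi')^{W'} \]
with $\crit(j)=\theta$ and $j(\theta)>\chi$. Moreover, $\theta$ is supercompact in $W$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a limit ordinal and $f\colon\alpha\to V_\alpha$. Call a pair $(\eta,x)$ with $\eta>\alpha$ and $x\in V_\eta$ a \emph{failure for $f$} if there is no elementary $j\colon V_\eta\to V_{\eta'}$ with $\crit(j)=\alpha$, $j(\alpha)>\eta$ and $j(f)(\alpha)=x$.

\begin{claim}
There is $\ell\colon\theta\to V_\theta$ which has no failure.
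\end{claim}

\begin{proof}
Define $\ell$ by recursion. Suppose that $\alpha$ is a limit ordinal, $\ell\res\alpha$ maps into $V_\alpha$, and $V_\theta$ believes that $\ell\res\alpha$ has a failure. Then choose a failure $(\eta,x)$ in the sense of $V_\theta$ with $\eta$ least, and let $\ell(\alpha)=x$. In all other cases let $\ell(\alpha)=\emptyset$.

Suppose that $\ell$ has a failure, and let $\eta$ be the least first coordinate of one. Choose a limit ordinal $\zeta>\eta$ such that $V_\zeta$ contains a witnessing embedding for every non-failure with first coordinate $\leq\eta$. Let $j\colon V_\zeta\to V_{\zeta'}$ be elementary with $\crit(j)=\theta$ and $j(\theta)>\zeta$. Then $V_{j(\theta)}$ correctly identifies the failures for $j(\ell)\res\theta=\ell$ with first coordinate $\leq\eta$. Hence $(\eta,j(\ell)(\theta))$ is a failure for $\ell$. But $j\res V_\eta$ shows that it is not.
\end{proof}

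Let $\bL$ be the following Easton support iteration of length $\theta$. Stage $\alpha$ is trivial unless $\alpha$ is inaccessible, $\ell\res\alpha$ maps into $V_\alpha$, and $\ell(\alpha)$ is a pair whose first entry is an $\bL_\alpha$-name for an $\alpha$-directed closed poset. In that case we force with this poset.

Let $W=V[G][h]$, where $h$ is generic for $\bQ=\dot\bQ^G$ and $\dot\bQ$ is forced to be $\theta$-directed closed. Let $\chi>\theta$ be regular with $\dot\bQ,\bL*\dot\bQ\in H(\chi)$. By the claim there is an elementary $j\colon V_{\chi+\omega}\to V_{\eta'}$ with
\[ \crit(j)=\theta,\qquad j(\theta)>\chi,\qquad j(\ell)(\theta)=(\dot\bQ,\chi). \]
Put $\chi'=j(\chi)$. Then $j(\bL)$ factors as $\bL*\dot\bQ*\dot\bT$. All nontrivial stages of $\bT$ are inaccessible cardinals above $\chi$, so $\bT$ is $\chi^+$-directed closed in $W$.

Let $K\subseteq\bT$ be generic over $W$ and let $G^*=G*h*K$. In $V[G^*]$, the map $j\res H(\chi)$ lifts to $j\colon H(\chi)[G]\to H(\chi')[G^*]$. The poset $j(\bQ)$ is $j(\theta)$-directed closed in $V[G^*]$, and $j''h\in V[G^*]$ is a directed subset of it of size ${<}\chi$. Let $q$ be a lower bound for $j''h$. If $h^*\subseteq j(\bQ)$ is generic and contains $q$, then $j$ lifts further to
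\[ j\colon H(\chi)[G][h]\to H(\chi')[G^*][h^*]. \]
The forcings involved belong to $H(\chi)$ and $H(\chi')$ respectively. So these structures are $H(\chi)^W$ and $H(\chi')^{W'}$, where $W'=V[G^*][h^*]$. Thus we may take $\bR$ to be $\bT$ followed by the part of $j(\bQ)$ below $q$.

Finally, given a cardinal $\gamma\geq\theta$, take $\chi>(2^{\gamma^{<\theta}})^W$. The sets $A\subseteq\mathcal P_\theta(\gamma)$ in $W$ with $j''\gamma\in j(A)$ form a normal fine $W$-ultrafilter. It belongs to $W$ by the closure of $\bR$. So $\theta$ is supercompact in $W$.
\end{proof}

\section{Singular limits of Chang systems}\label{sec:limits}

This section takes place in ZFC. We show that Chang systems placed cofinally below a singular cardinal make that cardinal good.

\begin{theorem}\label{thm:glue}
Let $\lambda$ be singular and let $\sigma$ be a cardinal with $\cf(\lambda)\leq\sigma<\lambda$. Suppose that for unboundedly many $\tau<\lambda$ there is a $(\sigma,\tau,\tau')$-Chang system with $\tau'<\lambda$. Then $\lambda$ is $\sigma^+$-Rowbottom.
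\end{theorem}

We first describe a heuristic picture. Suppose that $\cf(\lambda)=\omega$, and that the systems are given by actual ultrafilters whose degrees of completeness increase quickly to $\lambda$. Given a coloring $F$, form the tree of finite sequences $(B_0,\dots,B_n)$ of sets of the prescribed sizes such that $F$ takes at most $\sigma$ values on $B_0\cup\dots\cup B_n$. If we iterate the ultrafilters, their seeds form a branch through the image of this tree. As in \cite{BM}, absoluteness puts a branch into the iterate, and elementarity brings one back to $V$.

In our application the ultrafilters do not survive, and $\cf(\lambda)$ is arbitrary. We therefore work with the approximations directly, allowing them to be indexed by arbitrary finite subsets of $\cf(\lambda)$.

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Let $\rho=\cf(\lambda)$, and fix $\gamma<\lambda$ and $F\colon[\lambda]^{<\omega}\to\gamma$. For $i<\rho$ choose a $(\sigma,\tau_i,\tau_i')$-Chang system $\bD_i$, with sets $S^i_d$, in such a way that $\tau_i'<\lambda$, the $\tau_i$ are cofinal in $\lambda$, and
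\[ \gamma,\sigma\leq\tau_0,\qquad \tau_l'\leq\tau_i\ \text{ for all } l<i<\rho. \]
Let $\bD=\prod_{i<\rho}\bD_i$ with full support. This poset is $\sigma^+$-closed.

For $d\in\bD$ and finite $u\subseteq\rho$, let $T(u,d)$ be the collection of all finite sets which are contained in $\bigcup_{i\in u}B_i$ for some choice of sets $B_i\in S^i_{d(i)}$. Note that $T(\emptyset,d)=\{\emptyset\}$, and that $T(u,e)\subseteq T(u,d)$ when $e\leq d$.

\begin{claim}
Let $u\subseteq\rho$ be finite, let $d\in\bD$, and let $\cA$ be a family of at most $\sigma$ functions from $[\lambda]^{<\omega}$ to $\gamma$. Then there is $e\leq d$ with
\[ |\{f(s)\st f\in\cA,\ s\in T(u,e)\}|\leq\sigma. \]
\end{claim}

\begin{proof}
We argue by induction on $|u|$, the case $u=\emptyset$ being trivial. Let $i=\max u$ and $v=u\setminus\{i\}$. For $s\in[\tau_i']^{<\omega}$, let $\Phi(s)$ be the function
\[ \cA\times[\tau_i]^{<\omega}\to\gamma,\qquad (f,t)\mapsto f(t\cup s). \]
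Since $\gamma,\sigma\leq\tau_i$, the map $\Phi$ has at most $2^{\tau_i}$ values. Apply Definition \ref{def:system}(b) in coordinate $i$, and choose a representative for each of the remaining values. This gives $d'\leq d$ and a set $E\subseteq[\tau_i']^{<\omega}$ of size at most $\sigma$ such that for every finite subset $s$ of a member of $S^i_{d'(i)}$ there is $s^*\in E$ with $\Phi(s)=\Phi(s^*)$.

Let $\cA'$ consist of the functions $t\mapsto f(t\cup s^*)$ for $f\in\cA$ and $s^*\in E$. Then $|\cA'|\leq\sigma$. Let $e\leq d'$ be given by the inductive hypothesis for $v$ and $\cA'$.

Every member of $T(u,e)$ has the form $t\cup s$, where $t\in T(v,e)$ and $s$ is a finite subset of a member of $S^i_{d'(i)}$. We have $t\subseteq\tau_i$, because $\tau_l'\leq\tau_i$ for $l\in v$. Hence $f(t\cup s)=f(t\cup s^*)$ for all $f\in\cA$. The right hand side is a value of a member of $\cA'$ on $T(v,e)$, and there are at most $\sigma$ such values.
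\end{proof}

There are $\rho\leq\sigma$ finite subsets of $\rho$. Apply the claim to each of them in turn with $\cA=\{F\}$, taking lower bounds at limit steps and at the end. We obtain $d\in\bD$ such that $F$ takes at most $\sigma$ values on $T(u,d)$ for every finite $u\subseteq\rho$.

Choose $B_i\in S^i_{d(i)}$ for all $i<\rho$, and let $H=\bigcup_{i<\rho}B_i$. Then $|H|=\sup_i\tau_i=\lambda$. Every finite subset of $H$ belongs to some $T(u,d)$, so $|F[H]|\leq\rho\cdot\sigma=\sigma$.
\end{proof}

\section{Chang systems from an extendible cardinal}\label{sec:systems}

From now on $\theta$ is extendible in $V$, and $W_0=V[G]$ is the extension given by Proposition \ref{prop:resurrection}. The aim of this section is to produce Chang systems with $\tau$ as large as we like, while $\sigma=\theta^+$ stays fixed.

\begin{theorem}\label{thm:system}
Let $W$ be an extension of $W_0$ by a $\theta$-directed closed set forcing. Suppose that in $W$ we have $2^\theta=\theta^+$, that $\tau>\theta$ is a cardinal, and that $\chi>2^{2^\tau}$ is a sufficiently large regular cardinal. Let $W'$ and $j$ be as in Proposition \ref{prop:resurrection}, and put $\mu=j(\theta)$ and $\tau'=j(\tau)$.

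If $g\subseteq\Col(\tau^+,{<}\mu)$ is generic over $W'$, then there is a $(\theta^+,\tau,\tau')$-Chang system in $W'[g]$.
\end{theorem}

\begin{proof}
The models $W$ and $W'$ have the same cardinals up to $\chi$, and $\tau^+<\chi<\mu<\tau'$. By elementarity, $\mu$ is inaccessible in $W'$.

Work in $W'$. Let $Z=[\tau']^\tau$. Say that $\Phi$ is a \emph{coloring} if it is a function on $[\tau']^{<\omega}$ with at most $\mu$ values, and for such $\Phi$ let
\[ C_\Phi=\{B\in Z\st|\Phi[B]|\leq\theta^+\}. \]
The first claim is proved by the method of \cite{Ha} and \cite{EsHa}.

\begin{claim}\label{cl:chang}
$C_\Phi\neq\emptyset$ for every coloring $\Phi$.
\end{claim}

\begin{proof}
In $W$, for infinite cardinals $\alpha,\beta<\theta$, call $\Psi\colon[\tau]^{<\omega}\to\theta$ \emph{$(\alpha,\beta)$-bad} if $|\Psi[B]|>\alpha$ for all $B\in[\tau]^\beta$. Let $\Psi_{\alpha,\beta}$ be an $(\alpha,\beta)$-bad function if there is one, and the zero function otherwise. The sequence $\vec\Psi$ of these functions belongs to $H(\chi)^W$.

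Suppose that the claim fails. Then $W'$ has a function from $[\tau']^{<\omega}$ to $\mu$ which takes more than $\theta^+$ values on every $B\in Z$. Both $\theta^+$ and $\tau$ are cardinals below $\mu$. So by elementarity $\Psi^*=j(\vec\Psi)_{\theta^+,\tau}$ is such a function.

For $s\in[\tau]^{<\omega}$ define $c_s\in W$ by $c_s(\alpha,\beta)=\Psi_{\alpha,\beta}(s)$. Then
\[ \Psi^*(j(s))=j(c_s)(\theta^+,\tau), \]
so this value depends only on $c_s$. Each $c_s$ maps a subset of $\theta\times\theta$ to $\theta$, and hence there are at most $(2^\theta)^W=\theta^+$ distinct functions $c_s$. The set $B=j''\tau$ belongs to $Z$, and all its finite subsets are of the form $j(s)$. Therefore $|\Psi^*[B]|\leq\theta^+$, a contradiction.
\end{proof}

\begin{claim}\label{cl:ultrafilter}
In $W'$ there is a $\mu$-complete ultrafilter $\cU$ on $Z$ which contains $C_\Phi$ for every coloring $\Phi$.
\end{claim}

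\begin{proof}
Let $(\Phi_\xi\st\xi<\zeta)$ be colorings, where $\zeta<\mu$. As $\mu^{<\mu}=\mu$, the function $\Phi(s)=(\Phi_\xi(s)\st\xi<\zeta)$ is a coloring, and $C_\Phi\subseteq\bigcap_{\xi<\zeta}C_{\Phi_\xi}$. By Claim \ref{cl:chang}, the sets $C_\Phi$ therefore generate a proper $\mu$-complete filter on $\mathcal P(\tau')$. This filter contains $Z$.

Since $\theta$ is supercompact in $W$, every proper $\theta$-complete filter on $\mathcal P(\tau)$ extends there to a $\theta$-complete ultrafilter. This holds in $H(\chi)^W$, because $\chi>2^{2^\tau}$. Now apply $j$.
\end{proof}

It remains to see what is left of $\cU$ after the collapse. The argument follows the construction of ideals with closed dense sets due to Laver and to Galvin, Jech and Magidor \cite{GJM}. We regard $\bC=\Col(\tau^+,{<}\mu)$ as the set of partial functions $p$ on $\mu\times\tau^+$ of size at most $\tau$ with $p(\alpha,\xi)<\alpha$. It is $\tau^+$-closed and $\mu$-c.c. The phrase ``almost all'' refers to $\cU$.

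A \emph{tag} is a function $r\in W'$ with $\dom(r)\in\cU$ and values in $\bC$. For a tag $r$ let
\[ r_\infty=\{x\st x\in r(B)\text{ for almost all }B\}. \]

\begin{claim}\label{cl:tags}
If $r$ is a tag, then $r_\infty\in\bC$, and every $p\leq r_\infty$ is compatible with $r(B)$ for almost all $B$.
\end{claim}

\begin{proof}
By $\mu$-completeness, any subset of $r_\infty$ of size at most $\tau^+$ is contained in some $r(B)$. It follows that $|r_\infty|\leq\tau$ and that $r_\infty$ is a condition.

Let $p\leq r_\infty$ and $y\in\dom(p)$. There are fewer than $\mu$ possible values at $y$. So $r(B)(y)$ is either undefined for almost all $B$, or has a fixed value for almost all $B$. In the second case that value is $r_\infty(y)=p(y)$. Intersecting these at most $\tau$ many sets in $\cU$ proves the claim.
\end{proof}

Order the tags by letting $r'\leq r$ if $\dom(r')\subseteq\dom(r)$ and $r'(B)\leq r(B)$ for all $B\in\dom(r')$. In $W'[g]$, let $\bD$ be the set of tags $r$ with $r_\infty\in g$, and for $r\in\bD$ let
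\[ S_r=\{B\in\dom(r)\st r(B)\in g\}. \]
We verify Definition \ref{def:system}. The tag with constant value $\emptyset$ is in $\bD$, and $r'\leq r$ implies $S_{r'}\subseteq S_r$. By Claim \ref{cl:tags}, the conditions extending some $r(B)$ are dense below $r_\infty$. Hence $S_r\neq\emptyset$ for $r\in\bD$, and (a) holds.

\begin{claim}
$\bD$ is $\tau^+$-closed in $W'[g]$.
\end{claim}

\begin{proof}
Let $(r^\xi\st\xi<\zeta)$ be descending in $\bD$, where $0<\zeta<\tau^+$. This sequence is in $W'$ by the closure of $\bC$. Define a tag $r$ on $\bigcap_\xi\dom(r^\xi)$ by $r(B)=\bigcup_\xi r^\xi(B)$. By $\mu$-completeness, $r_\infty=\bigcup_\xi r^\xi_\infty$. A condition incompatible with this union is incompatible with some $r^\xi_\infty\in g$. So $r_\infty\in g$ by genericity, and $r$ is a lower bound in $\bD$.
\end{proof}

\begin{claim}
Definition \ref{def:system}(b) holds with $\sigma=\theta^+$.
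\end{claim}

\begin{proof}
In $W'[g]$ we have $2^\tau=\tau^+$. So it suffices to consider $r\in\bD$ and $\Phi=\dot\Phi^g$, where $\dot\Phi$ is forced to be a function from $[\tau']^{<\omega}$ to $\tau^+$.

Work in $W'$. For each $s$ choose a maximal antichain of conditions deciding $\dot\Phi(s)$, and let $\Phi^*(s)$ be the function sending each of its members to the value decided. By the $\mu$-c.c.\ we have $\Phi^*(s)\in V_\mu$, so $\Phi^*$ is a coloring. For $B\in C_{\Phi^*}$ it is forced that $|\dot\Phi[B]|\leq\theta^+$.

Let $p\leq r_\infty$. By Claims \ref{cl:ultrafilter} and \ref{cl:tags}, almost all $B$ belong to $C_{\Phi^*}\cap\dom(r)$ and are such that $r(B)$ is compatible with $p$. For these $B$, use the closure of $\bC$ to choose $r'(B)\leq p,r(B)$ and a set $a_B\subseteq\tau^+$ of size at most $\theta^+$ with
\[ r'(B)\Vdash\dot\Phi[B]=a_B. \]
As $2^{\tau^+}<\mu$, we may shrink the domain of $r'$ to a set in $\cU$ on which $a_B$ has a constant value $a$. Then $r'\leq r$ is a tag and $r'_\infty\leq p$.

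Since $p\leq r_\infty$ was arbitrary, some tag $r'$ obtained in this way satisfies $r'_\infty\in g$. This $r'$ belongs to $\bD$, and for the corresponding set $a$ we have $\Phi[B]=a$ for all $B\in S_{r'}$.
\end{proof}

Thus $\bD$ with the sets $S_r$ is a $(\theta^+,\tau,\tau')$-Chang system.
\end{proof}

\section{A model in which all singular cardinals are J\'onsson}\label{sec:model}

We will apply Theorem \ref{thm:system} along the ordinals, and use Theorem \ref{thm:glue} at limit stages. On its own, this only takes care of a club of singular cardinals. Once $\tau>\theta^{+\omega}$, each step creates further singular cardinals between $\mu$ and $\tau'$, and the later steps are too closed to affect them. The remedy is to make all singular cardinals between $\theta$ and $\tau$ good \emph{before} taking the step. The interval from $\mu$ to $\tau'$ is the image of this interval under $j$, and the collapse is small relative to its singular cardinals.

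\begin{definition}
A pair $(W,\lambda)$ is a \emph{stage} if $W$ is an extension of $W_0$ by a $\theta$-directed closed set forcing, $\lambda\geq\theta$ is a cardinal of $W$, and in $W$
\begin{enumerate}[(a)]
\item $2^\nu=\nu^+$ for all cardinals $\nu\in[\theta,\lambda)$, and
\item every singular cardinal in $(\theta,\lambda]$ is good.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:successor}
If $(W,\lambda)$ is a stage, then there is a $\lambda^+$-directed closed poset in $W$ such that each of its generic extensions $W''$ has a cardinal $\lambda'>\lambda^+$ with the following properties.
\begin{enumerate}
\item $(W'',\lambda')$ is a stage.
\item In $W''$ there is a $(\theta^+,\lambda^+,\lambda')$-Chang system.
\item If $\lambda=\theta^{+\alpha}$ with $\alpha<\theta$, then $\lambda'=\theta^{+(\alpha+3+\alpha+1)}$ in $W''$.
\end{enumerate}
\end{lemma}

\begin{proof}
First force with $\Add(\lambda^+,1)$. This adds no subsets of $\lambda$ and makes $2^\lambda=\lambda^+$. So, writing $\tau=\lambda^+$, we may assume that GCH holds in $W$ on the interval $[\theta,\tau)$. In particular $2^\theta=\theta^+$.

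Take $W'$, $j$, $\mu$, $\tau'$ and $g$ as in Theorem \ref{thm:system}, and put $W''=W'[g]$ and $\lambda'=\tau'$. The whole forcing is $\lambda^+$-directed closed, and (2) is the conclusion of that theorem.

We check (1). No subsets of $\tau$ are added in passing from $W$ to $W''$. Hence GCH still holds on $[\theta,\tau)$, and the singular cardinals in $(\theta,\tau)$ are still good. The cardinals of $W''$ in $(\tau,\tau']$ are $\tau^+$, then $\mu=\tau^{++}$, and then the cardinals of $W'$ in $(\mu,\tau']$. The L\'evy collapse gives $2^\tau=\tau^+$ and $2^{\tau^+}=\mu$.

By the elementarity of $j$, in $W'$ the cardinal $\tau'$ is a successor, GCH holds on $[\mu,\tau')$, and all singular cardinals in $(\mu,\tau')$ are good. By GCH on this interval, these singular cardinals are strong limits. The collapse has size $\mu$. So it preserves GCH on $[\mu,\tau')$ and the regularity of cardinals above $\mu$. By Lemma \ref{lem:good}(3), the singular cardinals in $(\mu,\tau')$ remain good. This proves (1).

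For (3), we have $\tau=\theta^{+(\alpha+1)}$ and $j(\alpha)=\alpha$. Hence $\tau'=\mu^{+(\alpha+1)}$ in both $W'$ and $W''$, while $\mu=\theta^{+(\alpha+3)}$ in $W''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:above}]
By the usual class forcing which adds no sets, we may assume that $W_0$ has a global well-ordering. We use it to choose names.

Define over $W_0$ a full support iteration $(\bP_\xi\st\xi\in\mathrm{Ord})$, with extensions $W_\xi$, together with names for a continuous increasing sequence of ordinals $\lambda_\xi$. Let $\lambda_0=\theta$. We maintain that $(W_\xi,\lambda_\xi)$ is forced to be a stage. At step $\xi$ we force with a poset given by Lemma \ref{lem:successor} for this stage, and let $\lambda_{\xi+1}$ be the resulting $\lambda'$.

All iterands from step $\xi$ on are $\lambda_\xi^+$-directed closed. Since the support is full, lower bounds can be taken coordinatewise, and so every quotient $\bP_\zeta/\bP_\xi$ is $\lambda_\xi^+$-directed closed in $W_\xi$. In particular $\bP_\zeta$ is $\theta$-directed closed, and
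\begin{equation}\label{eq:closure}
W_\zeta\text{ contains no new $\lambda_\xi$-sequences of elements of }W_\xi\qquad(\xi<\zeta).
\end{equation}

The pair $(W_0,\theta)$ is trivially a stage, and Lemma \ref{lem:successor} handles successor steps. The following claim allows the recursion to continue at limits.

\begin{claim}\label{cl:limit}
Let $\zeta$ be a limit ordinal. Then $(W_\zeta,\lambda_\zeta)$ is a stage. If $\lambda_\zeta$ is singular in $W_\zeta$, then it is $\sigma^+$-Rowbottom there for $\sigma=\max(\theta^+,\cf(\lambda_\zeta))$.
\end{claim}

\begin{proof}
By \eqref{eq:closure}, each $\lambda_\xi$ with $\xi<\zeta$ is a cardinal in $W_\zeta$, so $\lambda_\zeta$ is a limit cardinal. For the same reason GCH holds on $[\theta,\lambda_\zeta)$, and by Lemma \ref{lem:good}(2) all singular cardinals in $(\theta,\lambda_\zeta)$ are good.

For $\xi<\zeta$ there is a $(\theta^+,\lambda_\xi^+,\lambda_{\xi+1})$-Chang system in $W_{\xi+1}$. It remains one in $W_\zeta$, by Lemma \ref{lem:preserve} and \eqref{eq:closure} applied to $\xi+1$. If $\lambda_\zeta$ is singular, then $\sigma<\lambda_\zeta$, and Theorem \ref{thm:glue} applies to those systems for which $\lambda_\xi\geq\sigma$.
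\end{proof}

Let $W_\infty=\bigcup_\xi W_\xi$ be the extension by the direct limit of the iteration. For every cardinal $\gamma$, this class forcing factors as a set forcing followed by a $\gamma^+$-closed iteration. It is standard that such iterations preserve ZFC (see \cite{Re}), and \eqref{eq:closure} holds with $W_\infty$ in place of $W_\zeta$. The $\lambda_\xi$ are unbounded in the ordinals. So in $W_\infty$, GCH holds at and above $\theta$, and all singular cardinals above $\theta$ are good.

Let $\gamma\geq\theta$ and choose $\xi$ with $\lambda_\xi>\gamma^+$. By Proposition \ref{prop:resurrection}, $W_\xi$ has a normal fine ultrafilter on $\mathcal P_\theta(\gamma)$. This set has size at most $\gamma^+$, so by \eqref{eq:closure} the ultrafilter is still a normal fine ultrafilter in $W_\infty$. Hence $\theta$ is supercompact. We have proved (1) and (2).

For (3), let $\rho<\theta$ be infinite and regular, and write $\lambda_\xi=\theta^{+\alpha_\xi}$. The sequence of the $\alpha_\xi$ is increasing and continuous. By Lemma \ref{lem:successor}(3) and the regularity of $\rho$, we have $\alpha_\xi<\rho$ for all $\xi<\rho$. Thus $\lambda_\rho=\theta^{+\rho}$. This cardinal has cofinality $\rho<\theta$, so it is $\theta^{++}$-Rowbottom by Claim \ref{cl:limit} and Lemma \ref{lem:good}(2).
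\end{proof}

To deduce the second theorem, we remove the singular cardinals below $\theta$ by a small forcing.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start with the model of Theorem \ref{thm:above}. Its singular cardinals above $\theta$ are good strong limit cardinals. By Lemma \ref{lem:good}, they are J\'onsson after any forcing of size at most $\theta^+$. Such a forcing creates no new singular cardinals above $\theta$.

For (1), let $\rho\in\{\omega,\omega_1\}$ and force with $\Col(\rho,\theta^+)$, which has size $\theta^+$. In the extension the old $\theta^{++}$ is $\rho^+=2^\rho$, and GCH holds above $\rho$. If $\rho=\omega_1$, then the collapse also forces CH. So GCH holds, and every singular cardinal is J\'onsson. The old $\theta^{+\rho}$ is now $\aleph_\rho$, and it is $\rho^+$-Rowbottom by Theorem \ref{thm:above}(3) and Lemma \ref{lem:good}(3).

If there is an inaccessible cardinal, cut the universe at the least one. In the resulting model every uncountable limit cardinal is singular, and hence J\'onsson. On the other hand, $\omega$ and all infinite successor cardinals carry J\'onsson algebras by GCH and the results quoted in the introduction.

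For (2), use the theorem of Foreman, Magidor and Shelah \cite{FMS}: if $\theta$ is supercompact, then a poset of size $\theta$ forces Martin's Maximum together with $\theta=\aleph_2$. All singular cardinals of this extension lie above $\theta$, so they are J\'onsson.
\end{proof}

\section{Questions}

We have not determined the exact consistency strength of our conclusions. Theorem \ref{thm:glue} needs no large cardinals, but our construction of Chang systems returns to the same critical point $\theta$ at every step.

\begin{question}
Does the consistency of a proper class of supercompact cardinals imply the consistency of all singular cardinals being J\'onsson?
\end{question}

In $L$ no cardinal is J\'onsson, and Theorem \ref{thm:main} gives the opposite extreme under GCH. It remains to understand the patterns in between.

\begin{question}
Let $A$ be a set of countable limit ordinals. Assuming large cardinals, is there an $\omega_1$-preserving extension satisfying GCH in which, for countable limit $\alpha$, the cardinal $\aleph_\alpha$ is J\'onsson exactly when $\alpha\in A$?
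\end{question}

\end{document}
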